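\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amsfonts,geometry,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\RR}{\mathbb R}
\numberwithin{equation}{section}

\title{On the collapsing of nonnegatively curved ancient Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study why an ancient Ricci flow with bounded nonnegative curvature operator can fail to be a $\kappa$-solution. We work in all dimensions and make no Type I assumption. Suppose that the flow is simply connected and does not have the product of the cigar soliton with a Euclidean space as a backward limit. We prove that it is collapsed if and only if it collapses along the orbits of isometric circle actions. Thus every collapsed solution has infinite fundamental group, a cigar limit, or exact circle symmetries on a finite cover. The results hold more generally for weakly $\operatorname{PIC}2$ solutions.
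\end{abstract}

\section{Introduction to the Main Results}

Most of what is known about ancient Ricci flows in dimensions above two rests on Perelman's noncollapsing condition \cite{P}. It provides smooth limits, in particular the asymptotic shrinker, and these limits are the starting point of the symmetry and classification theorems.

\begin{Definition}[Noncollapsing]
A Ricci flow $(M^n,g(t))$ is \emph{noncollapsed} if there is a $\kappa>0$ such that every ball $B_t(x,r)$ on which the scalar curvature satisfies $R\leq r^{-2}$ has volume at least $\kappa r^n$. Otherwise it is \emph{collapsed}.
\end{Definition}

Problem 9.41 in \cite{CLN} asks whether this condition is automatic for nonflat Type I ancient solutions with nonnegative curvature operator. Cheng and Zhang \cite{ChZ1} proved that it is, provided that the sectional curvature is positive and the manifold is noncompact or of even dimension. The noncollapsed Type I solutions were classified by Li \cite{Li} and by Lynch and Royo Abrego \cite{LR}; they are locally symmetric.

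Behind this problem lies a broader one: \emph{what can make a nonnegatively curved ancient solution collapse?} The known examples suggest three causes. The first is an infinite fundamental group, as in $\mathbb S^{n-1}\times\mathbb S^1$. The second is Hamilton's cigar soliton $\Sigma$, which appears as a limit in the examples of \cite{BBLL} and in the flying wings \cite{La}. The third is a circle action with short orbits. It occurs without any cigar in the Type I solutions of Bakas, Kong and Ni \cite{BKN} on odd-dimensional spheres, and in Type II solutions such as Cao's steady solitons \cite{Ca} on $\mathbb C^m$, $m\geq2$. We prove that there is no fourth cause.

Throughout, an \emph{ancient solution} is a complete, connected, nonflat Ricci flow $(M^n,g(t))_{t\in(-\infty,0]}$ which has bounded curvature and is weakly $\operatorname{PIC}2$, that is, has nonnegative complex sectional curvature. The last condition follows from nonnegative curvature operator. For ancient flows with bounded curvature it also follows from the weak $\operatorname{PIC}1$ condition \cite{BCW}. Since there is no injectivity radius bound, limits are taken in tangent spaces.

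\begin{Definition}[Cigar limit]\label{cigar}
An ancient solution \emph{has a cigar limit} if there are $x_i\in M$ and $t_i\to-\infty$ with the following property. With $R_i=R(x_i,t_i)$, the flows $R_i\,g(t_i+t/R_i)$, pulled back by their time-zero exponential maps at $x_i$, converge locally smoothly on $\RR^n\times(-\infty,0]$ to the Ricci flow of $\Sigma\times\RR^{n-2}$ based at a tip.
\end{Definition}

\begin{Theorem}\label{Main}
Let $(M^n,g(t))$ be a simply connected ancient solution with no cigar limit. The following are equivalent.
\begin{enumerate}[(a)]
\item The solution is collapsed.
\item There are $t_k\to-\infty$, $p_k\in M$, and nonzero vector fields $K_k$, each generating an action of $\RR/\mathbb Z$ which is isometric for every $g(t)$, such that for every $a>0$ we have, uniformly on $B_{t_k}(p_k,a\sqrt{|t_k|})$,
\[
|t_k|R\leq C(a),\qquad |t_k|^{-1/2}|K_k|+|\nabla K_k|\longrightarrow0 .
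\]
\end{enumerate}
Moreover, the $K_k$ can be chosen in the center of the Lie algebra of Killing fields.
\end{Theorem}

The theory of Cheeger, Fukaya and Gromov \cite{CFG} gives local symmetries of a nearby metric on the collapsed part of a manifold. The symmetries in Theorem \ref{Main} are global and exact. They extend over the regions of high curvature, where the solution need not be collapsed at all.

\begin{Corollary}\label{three}
If an ancient solution is collapsed, then its fundamental group is infinite, or it has a cigar limit, or a finite cover carries circle actions as in Theorem \ref{Main}(b).
\end{Corollary}

We also obtain a noncollapsing theorem which involves neither a decay rate nor the parity of the dimension.

\begin{Corollary}\label{center}
A simply connected ancient solution with no cigar limit is noncollapsed if its Lie algebra of Killing fields has trivial center.
\end{Corollary}

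The absence of cigar limits is often easy to check.

\begin{Corollary}\label{examples}
The conclusions of Theorem \ref{Main} hold for a simply connected ancient solution in each of the following cases:
\begin{enumerate}[(i)]
\item $Ric\leq(\frac12-c)Rg$ for some $c>0$;
\item it is a steady gradient soliton with $n\geq3$, $Ric>0$ and $R\leq C/d(o,\cdot)$ for some point $o$;
\item it is of Type I, that is, $R\leq C/|t|$.
\end{enumerate}
\end{Corollary}

Note that every ancient solution satisfies the inequality in (i) with $c=0$.

Symmetry of collapsed ancient flows was previously known in special situations. In dimension two it follows from the classification; see \cite{DHS} and the references therein. Lai \cite{La} proved that three-dimensional steady gradient solitons are $O(2)$-symmetric. Krishnan, Pediconi and Sbiti \cite{KPS} proved, under additional hypotheses, that collapsed ancient \emph{homogeneous} flows are invariant under their collapsing torus; see also \cite{KP}. We expect Theorem \ref{Main} to remain true in the presence of cigar limits, as it does in Lai's theorem, but we do not prove this. Nor do we claim that a single circle works at all scales.

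The proof has three steps. First, we show that solutions of the Lichnerowicz heat equation depend only weakly on their initial values far from an $\ell$-center. Second, we show by Morse theory that loops near an $\ell$-center contract nearby; this yields a single-valued field of short geodesic loops. Third, we correct an approximate Killing field by the amount by which its flow fails to close up along these loops. The loops at different scales need not be related, so we follow the volume of the set of all approximate Killing fields instead of any one field.

The evolution of vector fields, and the improvement of approximate symmetries from scale to scale, come from Brendle \cite{B2}. Lai \cite{La} used the Lichnerowicz equation in a collapsed setting. Our volume count is in the spirit of the dimension estimates of Colding and Minicozzi \cite{CM}.

Section 2 draws two local consequences from the absence of cigar limits. Sections 3, 4 and 5 carry out the three steps. The corollaries are proved in Section 6.

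\section{The Curvature Scale and Cigar Limits}

We write $\Box=\partial_t-\Delta$. An ancient solution has nonnegative sectional curvature and $R>0$. Let $\lambda$ be the largest eigenvalue of $Ric$, let $\omega$ be the sum of its $n-2$ smallest eigenvalues, and put
\[
E:=R-2\lambda\geq0 .
\]
Since $R_{ikjl}R_{kl}\geq0$, we have $\Box\omega\geq0$ in the viscosity sense. The Harnack inequality of Hamilton \cite{H2} and Brendle \cite{B1} gives
\begin{gather}
\mathcal M_{ij}:=\Delta R_{ij}-\tfrac12\nabla_i\nabla_jR+2R_{ikjl}R_{kl}-R_{ik}R_{kj}\geq0,\notag\\
\partial_tR+2\langle\nabla R,V\rangle+2Ric(V,V)\geq0\quad\text{for all }V.\label{harnack}
\end{gather}
In particular $\partial_tR\geq|\nabla R|^2/R$. Thus curvature increases and distances decrease with time.

The reduced distance $\ell(\cdot,\tau)$ from any base point satisfies \cite[Section 7]{P}
\begin{equation}\label{ell}
\min\ell(\cdot,\tau)\leq\frac n2,\qquad |\nabla\ell|^2+R+|\partial_\tau\ell|\leq\frac{C\ell}{\tau},\qquad \Box(4\tau\ell)\geq-2n,
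\end{equation}
the last inequality in the barrier sense. If the base point is $(y,t)$, the constant path shows that $\ell(y,\tau)\leq\tau R(y,t)/3$. Hence
\begin{equation}\label{past}
R(z,t-\tau)\leq C\big(R(y,t)+\tau^{-2}d_{t-\tau}(y,z)^2\big).
\end{equation}

Define the \emph{curvature scale}
\[
\rho(y,t):=\min_{z\in M}\big(R(z,t)^{-1/2}+d_t(y,z)\big).
\]
It is $1$-Lipschitz in $y$, and locally Lipschitz and nonincreasing in $t$. We have $R\leq\rho^{-2}$, and Shi's estimates give $|\nabla^kRm|\leq C_k\rho^{-2-k}$.

The exponential map at $(y,t)$ is a local diffeomorphism on the ball of radius $c(n)\rho(y,t)$. We call the pulled-back flow a \emph{lift}. Given $(y_i,t_i)$ and $r_i\leq C\rho(y_i,t_i)$, the lifts, rescaled by $r_i^{-2}$, subconverge smoothly to a flow on a ball times $(-\infty,0]$. We call this a \emph{local limit}. It inherits the curvature condition and the Harnack inequalities.

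\begin{Lemma}\label{point}
The following hold at the base point of a local limit, if $R>0$ there.
\begin{enumerate}[(i)]
\item If $E=0$, then $\omega=0$.
\item If $\partial_tR=0$, then $\nabla R=0$ and $\nabla^2R=-2Ric^2$.
\item If $\partial_tR=0$, $\omega=0$ and $t_i\to-\infty$, then the solution has a cigar limit.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $e$ be a unit eigenvector for $\lambda$. All planes in $e^\perp$ are flat. They minimize the sectional curvature, so $Rm(u,v,e,v)=0$ for $u,v\perp e$. By polarization and the Bianchi identity, $Rm(u,v,\cdot,\cdot)=0$. In a suitable orthonormal basis of $e^\perp$ the only nonzero components are therefore $\mu_a=R_{aeae}$. For $a\neq b$, the reaction term in the evolution of $R_{abab}$ is $2\mu_a\mu_b$, and it is nonpositive at a minimum. So only one $\mu_a$ is nonzero, and $Ric$ has rank two.

(ii) This is a pointwise form of an argument of Hamilton \cite{H3}. We have $\nabla R=0$ by \eqref{harnack}, and $\mathcal M=0$ since $\tr\mathcal M=\frac12\partial_tR$. Therefore
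\[
\Box\,\partial_tR=2\langle Ric,\nabla^2R\rangle+2\partial_t|Ric|^2=4q(Ric),\qquad q(S):=\langle S,\nabla^2R\rangle+\tr(S\,Ric\,S).
\]
As $\partial_t^2R\leq0$ at this point, $\Delta\partial_tR\leq-4q(Ric)$. Now apply \eqref{harnack} to a vector field with $V=0$ and $\nabla V=S$ at the point, where $S$ is symmetric. The left side has a minimum there, so $\Delta\partial_tR+4q(S)\geq0$. Thus $S=Ric$ minimizes $q$, which is the assertion.

(iii) By the strong maximum principle, $\omega\equiv0$ on the local limit. On the maximal interval $(t_*,0]$ on which $R>0$, the Ricci tensor has rank two, and its kernel is parallel and independent of time. So the flow is locally the product of a surface with a flat factor. On the surface, $Q=\partial_t\log R-|\nabla\log R|^2$ is nonnegative, vanishes at the base point, and satisfies \cite{H1}
\[
\Box Q=2\langle\nabla Q,\nabla\log R\rangle+2\big|\nabla^2\log R+\tfrac12Rg\big|^2 .
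\]
Hence $Q\equiv0$, and the surface is a steady soliton whose potential has a critical point at the base point. It is thus a neighborhood of the tip of the cigar. In particular $t_*=-\infty$.

Now move the base times back by $1/R(y_i,t_i)$. By \eqref{past}, the rescaled curvature is then bounded on every bounded ball, so the pulled-back tensors subconverge on all of $\RR^n\times(-\infty,0]$. Where the limit is nondegenerate it is a Ricci flow, and so is real analytic in space \cite{K2}. It agrees with $\Sigma\times\RR^{n-2}$ near the origin, and the latter is nondegenerate on $\RR^n$. By continuation in the radius, they agree everywhere.
\end{proof}

\emph{From now until the end of Section 5, the solution has no cigar limit.}

\begin{Lemma}\label{tip}
There are $\delta>0$ and $t_0\leq0$ with the following property. At a point with $t\leq t_0$, $R\geq\frac14\rho^{-2}$ and $\partial_tR\leq\delta R^2$, we have $\nabla^2\sqrt R\leq-\delta\rho^{-3}g$ on some three-dimensional subspace.
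\end{Lemma}

\begin{proof}
Otherwise take counterexamples with $\delta\to0$ and $t\to-\infty$, and a local limit at the scale $\rho$. At its base point $R>0$ and $\partial_tR=0$. By Lemma \ref{point}(iii), $Ric$ has rank at least three there. Lemma \ref{point}(ii) gives a contradiction.
\end{proof}

\begin{Lemma}\label{kill}
There are $T\geq4$ and $t_0\leq0$ such that for every $b>0$ there is a $\delta>0$ with the following property. If $r=\rho(x,s)$, $t\leq t_0$, and
\[
(T-1)r^2\leq t-s\leq Tr^2,\qquad d_s(x,y)\leq br,\qquad\rho(y,t)\geq r/2,
\]
then $E(y,t)\geq\delta r^{-2}$.
\end{Lemma}

\begin{proof}
Suppose that for every integer $j\geq4$ the statement fails with $T=j$ and $t_0=-j$. Fix $j$, take the corresponding $b$ and a sequence of counterexamples with $\delta\to0$, and normalize $r=1$ and $s=0$. By the definition of $\rho$ there is a point $z$ with $R(z,0)\geq1$ and $d_0(y,z)\leq b+1$.

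By Lemma \ref{point}(i) and the strong maximum principle, $\omega$ vanishes on any local limit at $(y,t)$. By \eqref{past}, $\rho(\cdot,t-1)$ is bounded below along a minimizing geodesic from $y$ to $z$. Applying the strong maximum principle to a finite chain of local limits along it, we find that $\omega(z,\cdot)\to0$ uniformly on $[0,j-2]$. Choose a term of the sequence with $\omega(z,\cdot)\leq1/j$ there.

Put $s_0=0$ and $s_{l+1}=s_l+1/R(z,s_l)$. As long as $R(z,\cdot)$ grows by a factor of at least $1+\frac1{j-3}$ at each step, the next time is at most $j-2$. This cannot go on forever, since $R(z,\cdot)$ is bounded. Hence on some $[s_l,s_{l+1}]\subset[0,j-2]$ it grows by a smaller factor.

Rescale by $R(z,s_l)$, take the midpoint of this interval as the base time, and let $j\to\infty$. By \eqref{past} there is a local limit at $z$. At its base point $R=1$, $\partial_tR=0$ and $\omega=0$. This contradicts Lemma \ref{point}(iii).
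\end{proof}

Since the curvature is bounded and nondecreasing, the solution is noncollapsed if its restriction to $t\leq t_0$ is. We may therefore shift time and rescale so that $t_0=0$ in both lemmas and $R\leq1$.

Fix $o\in M$. From now on $\ell$ is based at $(o,0)$, and $p_\tau$ is an \emph{$\ell$-center}, a point with $\ell(p_\tau,\tau)\leq n/2$. With $d=d_{-\tau}(p_\tau,y)$, we have by \eqref{ell} and \cite[Lemma 3.2]{Ye}
\begin{equation}\label{centers}
\frac{d^2}{C\tau}-C\leq\ell(y,\tau)\leq C\Big(1+\frac{d^2}\tau\Big),\qquad \rho(y,-\tau)\geq\frac{c\,\tau}{\sqrt\tau+d}.
\end{equation}
The lower bound for $\ell$ uses only \eqref{ell} and distance distortion, and no noncollapsing.

If $\tau/2\leq s\leq\tau$, then $\ell(p_\tau,s)\leq C$, and so $d_{-s}(p_s,p_\tau)\leq C\sqrt\tau$. Summing over dyadic intervals, and using that distances decrease, we get
\begin{equation}\label{chain}
d_{-s}(p_s,p_\tau)\leq C\sqrt\tau\qquad\text{for }0\leq s\leq\tau,\quad p_0:=o .
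\end{equation}

\section{The Lichnerowicz Heat Equation}

Let $h$ be a symmetric $2$-tensor with $\partial_th=\Delta_Lh$, and let $|h|$ be its operator norm. Since the sectional curvature is nonnegative,
\begin{equation}\label{sub}
\Box|h|\leq2\lambda|h|
\end{equation}
in the viscosity sense. The potential $2\lambda$ may be much larger than $1/|t|$. However, volume decreases at the rate $R=2\lambda+E$, and Lemma \ref{kill} turns the difference into a definite gain.

\begin{Lemma}\label{L1}
There are $c,\beta,C>0$ with the following property. Let $\sigma>0$ and $\bar\rho=\min\{\rho,\sqrt\sigma\}$. If $u\geq0$ is a bounded solution of $\Box u=(2\lambda+c\rho^{-2})u$ on $[s,t]\subset[-\sigma,0]$, then
\[
\int_Mu\bar\rho^\beta\,dg_t\leq C\int_Mu\bar\rho^\beta\,dg_s .
\]
\end{Lemma}

\begin{proof}
Let $Z$ be the diffusion generated by $\Delta_{g(\cdot)}$, running \emph{forward} in time. By the Feynman--Kac formula the left side equals $\int_Muv\,dg_s$, where
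\[
v(x,s)=\mathbb E_{x,s}\Big[\exp\Big(\int_s^t(c\rho^{-2}-E)(Z_{t'},t')\,dt'\Big)\,\bar\rho(Z_t,t)^\beta\Big].
\]
Fix $t$, and let $U$ be the supremum of $v/\bar\rho^\beta$ over $M\times[-\sigma,t]$. It is finite because $\rho\geq1$. We must bound it uniformly.

Let $r=\bar\rho(x,s)$, let $T$ be as in Lemma \ref{kill}, and let $b$ be large. Stop $Z$ at the first time $t'$ at which one of the following happens:
\[
\text{(1) }t'=t;\quad\text{(2) }d_s(x,Z_{t'})=br;\quad\text{(3) }\rho(Z_{t'},t')=r/2;\quad\text{(4) }t'=s+Tr^2.
\]
Ties are assigned to the first case listed. Up to this time $\int\rho^{-2}\leq4T$, and at this time $\bar\rho\leq(b+1)r$. In case (4) we have $r<\sqrt\sigma$, so $r=\rho(x,s)$, and Lemma \ref{kill} gives $\int E\geq\delta(b)$.

To estimate the probability of (2), let $w=(r^2+d_s(x,\cdot)^2)^{1/2}$. Its $g(s)$-Hessian is at most $g(s)/r$ in the barrier sense. At any $(y,t')$ visited before stopping, $\rho(y,\cdot)\geq r/2$ on $[s,t']$. So at $y$ the metrics $g(t')$ and $g(s)$ are $C(T)$-equivalent, and their connections differ by at most $C(T)/r$. Hence $\Delta_{g(t')}w\leq C(T)/r$ there. The expectation of $w$ at the stopping time is thus at most $C(T)r$, and (2) has probability at most $\pi_b:=C(T)/b$.

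Fix $b$ with $\pi_b\log(2b+2)<\log2$. Then choose $\beta>0$, and afterwards $c>0$, so small that
\[
e^{-\delta(b)}(b+1)^\beta\leq2^{-\beta},\qquad \vartheta:=e^{4cT}\big((1-\pi_b)2^{-\beta}+\pi_b(b+1)^\beta\big)<1 .
\]
The strong Markov property gives $v(x,s)\leq\big(e^{4cT}(b+1)^\beta+\vartheta U\big)r^\beta$, where the first term comes from case (1). Taking the supremum bounds $U$.
\end{proof}

By \emph{working at scale $\tau$} we mean that the flow is rescaled so that the time $-\tau$ becomes $-1$, and that the $\ell$-centers are relabeled accordingly. We then write
\[
p=p_1,\qquad d=d_{-1}(p,\cdot),\qquad B(a)=B_{-1}(p,a).
\]
Constants may depend on the solution, but not on $\tau$.

\begin{Proposition}\label{confine}
There is a $\Lambda\geq4$ such that the following holds at every scale. Let $h$ be a bounded solution of $\partial_th=\Delta_Lh$ on $[-\Lambda,-1]$ with $|h|\leq\exp\big(d_{-\Lambda}(p_\Lambda,\cdot)/\sqrt\Lambda\big)$ at time $-\Lambda$. Then
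\[
|h|\leq Ce^{Cd}\ \text{ on }[-\Lambda,-1],\qquad|\nabla^kh|\leq C_ke^{d/3}\ \text{ at time }-1 .
\]
\end{Proposition}

\begin{proof}
Put $r=d_{-\Lambda}(p_\Lambda,\cdot)/\sqrt\Lambda$. Let $u_1$ solve the equation of Lemma \ref{L1} with $u_1=e^{-r}$ at time $-\Lambda$. By that lemma, with $\sigma=\Lambda$, and by volume comparison,
\[
\int_Mu_1\bar\rho^\beta\,dg_t\leq C(\Lambda)V,\qquad V:=\Vol_{-\Lambda}B_{-\Lambda}(p_\Lambda,\sqrt\Lambda).
\]
The curvature on this ball is at most $C(\Lambda)$ until time $-1$, so its volume stays comparable to $V$. Let $x\in M$ and $t\in[-\Lambda,-1]$. By \eqref{ell} and \eqref{centers}, $d_t(p_\Lambda,x)\leq C(\Lambda)(1+d(x))$ and $\rho(x,t)\geq2\varrho$, where $\varrho=c(\Lambda)/(1+d(x))$. Volume comparison gives
\[
\Vol_tB_t(x,\varrho)\geq c(\Lambda)(1+d(x))^{-2n}V .
\]
The parabolic mean value inequality holds on this ball for averaged integrals, with no lower volume bound \cite{SC}. Near the initial time we apply it in the form which also uses $u_1(\cdot,-\Lambda)\leq1$. We obtain
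\begin{equation}\label{u1}
u_1\leq C(\Lambda)(1+d)^{2n+\beta}.
\end{equation}

Next let $\zeta=(1+4|t|\ell/\Lambda)^{1/2}$. By \eqref{ell}, $\Box\zeta\geq-n/\Lambda$ and $|\nabla\zeta|^2\leq C/\Lambda$. So for every $A>0$ the function
\[
u_0=\exp\big(A\zeta+C(A+A^2)(t+\Lambda)/\Lambda\big)
\]
satisfies $\Box u_0\geq0$.

Let $\theta=c/(1+c)$, with $c$ from Lemma \ref{L1}, and put $u=u_0^\theta u_1^{1-\theta}$. By concavity of the geometric mean, and since $\rho^{-2}\geq2\lambda$,
\[
\Box u\geq(1-\theta)(2\lambda+c\rho^{-2})u\geq2\lambda u .
\]
By \eqref{centers} we can choose $A$, independently of $\Lambda$, so that $u\geq e^r$ at time $-\Lambda$. Then \eqref{sub} and the maximum principle give $|h|\leq u$. Together with \eqref{u1}, this proves the first estimate.

For $t\in[-2,-1]$ we have $\zeta\leq1+C(1+d)/\sqrt\Lambda$, with $C$ independent of $\Lambda$. So for large $\Lambda$ we get $|h|\leq C(\Lambda)e^{d/4}$ on this interval. Interior estimates on lifts of radius $c/(1+d)$ prove the second estimate.
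\end{proof}

\section{The Short Loops}

In this section and the next, $M$ is simply connected. We show that loops near an $\ell$-center contract within a bounded rescaled distance. For noncollapsed Type I solutions this is a step in \cite{LR}, where it follows from distance distortion. In general a spanning disk could be dragged far away by a region of high curvature, and we must push it off such regions.

\begin{Lemma}\label{morse}
Let $f$ be a smooth function on $M\times[0,\sigma]$ with $\{f\leq1\}$ compact. Suppose that at each point, either $\partial_sf<0$, or the spatial Hessian of $f$ is negative definite on a three-dimensional subspace. Let $\alpha$ be a loop contained in $\{f(\cdot,s)<0\}$ for all $s$. If $\alpha$ contracts in $\{f(\cdot,0)<0\}$, then it contracts in $\{f(\cdot,\sigma)<1\}$.
\end{Lemma}

\begin{proof}
On $\{f\leq1\}$ the hypotheses persist under $C^2$-small perturbations. By transversality we may assume that $0$ is a critical value of $f(\cdot,s)$ for only finitely many $s$, all interior, and that at the corresponding critical points the Hessian is nondegenerate and $\partial_sf\neq0$. As $s$ increases, $\{f(\cdot,s)\leq0\}$ changes by isotopies and by attaching or removing handles, all away from $\alpha$. A handle is removed only where $\partial_sf>0$. Its index is then at least three, so its removal does not change the fundamental group.
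\end{proof}

In the next lemma and proposition, $s=-t$ denotes backward time.

\begin{Lemma}\label{P}
There is a function $P$, smooth in space and locally Lipschitz in time, with $c\leq\rho P\leq C$ and $\partial_sP\leq C\rho^{-3}$, such that near each point one of the following holds: $\partial_sP\leq-c\rho^{-3}$, or $\nabla^2P\leq-c\rho^{-3}g$ on a three-dimensional subspace.
\end{Lemma}

\begin{proof}
Suppose that $R(y)<\rho(y)^{-2}$. Then a minimizer $z$ in the definition of $\rho(y)$ differs from $y$. Moving $z$ towards $y$ shows that $|\nabla R^{-1/2}|(z)\geq1$. By \eqref{harnack}, $\partial_tR\geq4R^2$ at $z$. Since distances increase with $s$, we conclude that
\begin{equation}\label{grow}
\partial_s\rho\geq2/\rho\qquad\text{almost everywhere on }\{R<\rho^{-2}\}.
\end{equation}

We now smooth $1/\rho$. Let $\chi$ be a smooth function with $\chi=1$ on $(-\infty,1]$, $\chi'<0$ on $(1,4)$, and $\chi=0$ on $[4,\infty)$. For a small $\eta=\eta(n)$ put
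\[
\psi(y)=\sum_{r\in2^{\mathbb Z}}r^{-1}\big\langle\chi\big(\rho(\exp_y\eta rv)/r\big)\big\rangle,
\]
where $v$ is averaged against a fixed smooth radial probability density supported in the unit ball of $T_yM$. The terms with $r\geq2\rho(y)$ equal $r^{-1}$, and those with $r\leq\rho(y)/5$ vanish. The others are mollifications on a lift. Hence $\psi$ is comparable to $1/\rho$, and $|\nabla^2\psi|\leq C\rho^{-3}$.

To differentiate in time, move $v$ with an evolving orthonormal frame. In the nonconstant terms, $\exp_y\eta rv$ then moves with speed at most $C\eta/\rho$. Since $\partial_s\rho\geq0$, we get $\partial_s\psi\leq C\eta\rho^{-3}$. If $R(y)<\frac14\rho(y)^{-2}$, then \eqref{grow} holds on the balls over which we average, because $|\nabla R|\leq C\rho^{-3}$. A term with $\frac32\leq\rho(y)/r\leq3$ then gives $\partial_s\psi\leq-c\rho^{-3}$.

Let $P=\sqrt R+\varepsilon\psi$ with $\varepsilon$ small, and let $\delta$ be as in Lemma \ref{tip}. The first alternative holds where $R<\frac14\rho^{-2}$, thanks to $\psi$. It holds where $R\geq\frac14\rho^{-2}$ and $\partial_tR>\delta R^2$, thanks to $\sqrt R$. At the remaining points, Lemma \ref{tip} gives the second alternative.
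\end{proof}

\begin{Proposition}\label{fill}
For every $a$ there is an $a'$ such that, at all sufficiently large scales, every loop in $B(a)$ contracts in $B(a')$.
\end{Proposition}

\begin{proof}
We do not rescale here. Let $\sigma\geq1$, and let $\alpha$ be a loop in $B_{-\sigma}(p_\sigma,a\sqrt\sigma)$. Let $D$ be the solution of $\Box D=0$ on $[-2\sigma,0]$ with linear growth and initial value $d_{-2\sigma}(p_{2\sigma},\cdot)$. It is nonnegative and proper, and $|\nabla D|\leq1$. For $s\leq\sigma$, interior estimates give $|\nabla^2D|\leq C/\min\{\rho,\sqrt\sigma\}$.

We need a pointwise bound for $\Delta D$. It comes from an identity of the kind used in \cite{P,Ba}. For $\xi\in\RR$, the function $w=2R+2\xi\Delta D+\xi^2(1-|\nabla D|^2)$ satisfies
\[
\Box w=2|Ric|^2+2|Ric+\xi\nabla^2D|^2\geq\tfrac2n(R+\xi\Delta D)^2 .
\]
Where $w<0$, the right side is at least $w^2/2n$. So $w\geq-2n/(2\sigma-s)$. Minimizing over $\xi$ gives
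\begin{equation}\label{Dt}
|\partial_sD|^2=|\Delta D|^2\leq2R+\frac{2n}{2\sigma-s}.
\end{equation}
Applying this at the $\ell$-centers on successive dyadic intervals, we get $D(p_s,-s)\leq C\sqrt\sigma$ for all $s\in[0,2\sigma]$.

On $M\times[0,\sigma]$ consider
\[
f=D+sP-A_1\sqrt{s+1}-A_2\sqrt\sigma .
\]
Let $A_0$ be large. Where $s>A_0\rho^2$, Lemma \ref{P} shows that either $\partial_sf$, or $\nabla^2f$ on a three-dimensional subspace, is at most $C\rho^{-1}-cs\rho^{-3}<0$. Where $s\leq A_0\rho^2$, we have $1/\rho\leq C/\sqrt{s+1}$ since $\rho\geq1$, and so $\partial_sf<0$ if $A_1$ is large. After a small mollification in $s$, the function $f$ satisfies the alternative in Lemma \ref{morse}.

By \eqref{chain}, the loop $\alpha$ stays within distance $C(a)\sqrt\sigma$ of $p_s$ at each time $-s$. By \eqref{centers}, $D+sP\leq C(a)\sqrt\sigma$ on $\alpha$. At time $0$ the loop lies in $B_0(o,C(a)\sqrt\sigma)$. This ball is simply connected for large $\sigma$, because $M$ is simply connected and $d_0(o,\cdot)$ has no critical points outside a compact set \cite{G}. Hence, for large $A_2=A_2(a)$, all the hypotheses of Lemma \ref{morse} hold.

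So $\alpha$ contracts in a set on which $D\leq C(a)\sqrt\sigma$ and $R\leq C(a)/\sigma$ at time $-\sigma$. Integrating \eqref{Dt} over $s\in[\sigma,2\sigma]$, we find that $d_{-2\sigma}(p_{2\sigma},\cdot)\leq C(a)\sqrt\sigma$ on this set. By \eqref{chain} the proof is complete.
\end{proof}

\begin{Proposition}\label{loops}
Suppose that the solution is collapsed, and let $a,\varepsilon>0$. At all sufficiently large scales there is a nowhere vanishing smooth vector field $\gamma$ on $B(a)$ with
\[
\exp_y\gamma(y)=y\ \text{ for all }y,\qquad\|\gamma\|_{C^5}\leq\varepsilon .
\]
\end{Proposition}

\begin{proof}
First, $\Vol B(1)\to0$ as the scale tends to infinity. Otherwise, by \eqref{centers}, the asymptotic reduced volume based at $(o,0)$ would be positive. By \cite[Lemma 3.1]{Yo}, it bounds from below the reduced volumes based at all earlier points. The solution would then be noncollapsed by \cite[7.3]{P}. This argument is the one in \cite[Section 7.2]{ChZ2}.

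It suffices to prove the assertion along a subsequence of any sequence of scales tending to infinity. By \eqref{centers}, the curvature and its derivatives are uniformly bounded on each $B(b)$. We use the following facts from \cite{Fu} and \cite{CFG}, whose constructions are local. The oriented orthonormal frame bundles subconverge to a smooth Riemannian manifold. For each $b$, a neighborhood of the part over $B(b)$ eventually fibers over an open subset of this limit. The fibration is an $SO(n)$-equivariant almost Riemannian submersion with uniformly bounded Hessian. Its fibers are closed and connected, and their intrinsic diameters tend to zero.

Let $F_u$ be the fiber through a frame $u$. It has positive dimension, since the volume tends to zero, and it is almost flat. By the almost flat manifold theorem \cite{BK,CFG}, $F_u$ is not simply connected, and the injectivity radius of its universal cover, divided by $\operatorname{diam}F_u$, tends to infinity.

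The groups $\pi_1(F_u,u)$ form a local system. By equivariance, its monodromy is trivial along loops in an $SO(n)$-orbit. By Proposition \ref{fill}, if $b$ is large, every loop of frames over $B(a+1)$ is homotopic over $B(b)$ to such a loop. So the local system is trivial over $B(a+1)$.

Take a shortest noncontractible loop in $F_{u_0}$ based at a frame $u_0$ over $p$, and extend its class to a section of the local system. Horizontal transport along paths of bounded length is uniformly bi-Lipschitz between fibers. Hence, at each frame $u$ over $B(a)$, the section is represented by a loop of length at most $C(a)\operatorname{diam}F_u$. It is therefore represented by a unique geodesic loop of $F_u$ with this length bound, and this loop depends continuously on $u$.

Let $u$ lie over $y$. Project the loop to $M$, lift it by $\exp_y$, and call the endpoint $\gamma(y)$. This is independent of $u$, because $SO(n)$ is connected and the short vectors in $\exp_y^{-1}(y)$ form a discrete set. On the lift, $\exp\gamma$ is a local deck transformation which moves a frame by $o(1)$. Being an isometry, it is smoothly $o(1)$-close to the identity. Finally $\gamma(y)\neq0$. Otherwise the loop would lift to a loop of length $o(1)$ and bounded geodesic curvature, smooth except at its base point, in the frame bundle of the lift. This is impossible, since that bundle has bounded geometry.
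\end{proof}

\section{Killing Fields and Collapsing}

We work at scale $\tau$, with the metric $g(-1)$. For a vector field $X$ put
\[
jX:=\big(X(p),\ \text{skew part of }\nabla X(p)\big)\in J_\tau:=T_pM\oplus\mathfrak{so}(T_pM),
\]
\[
\|X\|_\tau:=\sup_M\,e^{-d}\sum_{k=0}^2|\nabla^k\Lie_Xg| .
\]
The space $J_\tau$ carries its Euclidean norm. Let $\mathcal X$ be the space of smooth vector fields $X$ with $X$ and $\nabla X$ bounded. We define a seminorm on $J_\tau$ by
\[
N_\tau(v):=\inf_{X\in\mathcal X}\big(\|X\|_\tau+|jX-v|\big)\leq|v| .
\]

\begin{Lemma}
For $a\geq1$ and $k\geq1$ we have
\begin{align}
\|X\|_{C^{k+1}(B(a))}&\leq C(a,k)\big(|jX|+\|\Lie_Xg\|_{C^k(B(a))}\big),\label{korn}\\
\|X\|_{C^3(B(a+1))}&\leq Ca^C\big(|jX|+\|\Lie_Xg\|_{C^2(B(a+2))}\big).\label{poly}
\end{align}
\end{Lemma}

\begin{proof}
The tensor $\nabla^2X$ is a linear combination of $Rm*X$ and $\nabla\Lie_Xg$. Integrating along minimizing geodesics from $p$ gives \eqref{korn}.

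Along such a geodesic $\alpha$ we have $X''+Rm(X,\alpha')\alpha'=F$, with $|F|\leq C|\nabla\Lie_Xg|$. There are no conjugate points in the interior of $\alpha$, and the curvature is nonnegative. So, by Rauch's theorem, a Jacobi field with $J(s)=0$ satisfies $|J(t)|\leq(t-s)|J'(s)|$ for $t\geq s$. Multiply $X$ by a cutoff function which vanishes near $s=0$ and equals $1$ for $s\geq1$. Duhamel's formula then gives
\[
|X(\alpha(L))|\leq CL\Big(\|X\|_{C^1(B(1))}+\int_0^L|F|\Big),\qquad L\geq1 .
\]
This bounds $X$ on $B(a+2)$. Since $\rho\geq c/a$ there, interpolation and the formula for $\nabla^2X$ give \eqref{poly}.
\end{proof}

\begin{Lemma}\label{evolve}
There are linear isomorphisms $\Phi:J_{\Lambda\tau}\to J_\tau$, with $|\Phi|+|\Phi^{-1}|\leq C$, having the following property. For every $Y_0\in\mathcal X$ with $\|Y_0\|_{\Lambda\tau}\leq m$ there is a $Y\in\mathcal X$ such that, at scale $\tau$,
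\[
|\nabla^k\Lie_Yg|\leq C_kme^{d/3},\qquad|jY-\Phi jY_0|\leq Cm .
\]
In particular, $N_\tau(\Phi v)\leq CN_{\Lambda\tau}(v)$.
\end{Lemma}

\begin{proof}
Given $v\in J_{\Lambda\tau}$, transport it at time $-\Lambda$ along a minimizing geodesic from $p_\Lambda$ to $p$, using the linear ODE satisfied by the $1$-jets of Killing fields. Regard the result as the $1$-jet of a vector field at $p$, and apply $j$ with the metric $g(-1)$. This defines $\Phi v$. The geodesic has bounded length, the curvature along it is bounded, and the two metrics and connections at $p$ are uniformly comparable. So $\Phi$ is bounded. A $g(-\Lambda)$-skew endomorphism has imaginary eigenvalues, and these are bounded by its $g(-1)$-skew part. So $\Phi^{-1}$ is bounded too.

Solve $\partial_tY=\Delta Y+Ric(Y)$ on $[-\Lambda,-1]$ with initial value $Y_0$. The solution stays in $\mathcal X$. By \cite[Section 5]{B2}, the tensor $h=\Lie_Yg$ solves the Lichnerowicz heat equation, so Proposition \ref{confine} gives the first estimate. It also gives $|h|\leq Cm$ near $p$ on $[-\Lambda,-1]$. Local estimates up to the initial time give the same bound for $\nabla h$ and $\nabla^2h$.

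Since $\partial_tY=\operatorname{div}h-\frac12\nabla\tr h$, the $1$-jet of $Y$ at $p$ changes by at most $Cm$. The $1$-jet of $Y_0$ satisfies the transport equation up to an error of at most $Cm$. This proves the second estimate.
\end{proof}

\begin{Proposition}\label{improve}
Suppose that the solution is collapsed, and let $\delta\in(0,1)$. At every sufficiently large scale $\tau$, one of the following holds.
\begin{enumerate}[(A)]
\item There is a nonzero central Killing field $K$ with $|jK|\leq\delta$ whose time-one flow is the identity.
\item There is a $v\in J_{\Lambda\tau}$ with $N_{\Lambda\tau}(v)=1$ and $N_\tau(\Phi v)\leq\delta$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We will choose $a$ large and then $\varepsilon$ small. Let $\gamma$ be the vector field on $B(a+3)$ given by Proposition \ref{loops}. Constants denoted by $C$ do not depend on $a$ or $\varepsilon$.

\emph{Step 1: the closing defect.} Let $\varphi^X_s$ be the flow of a vector field $X$. Where $X$ is small, define a vector field $W_X$ by the following identity on lifts:
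\[
\exp W_X=(\exp\gamma)^{-1}\circ\varphi_1^X .
\]
Here $\exp W$ is the map $y\mapsto\exp_yW(y)$. Because $\gamma$ is single-valued, $W_X$ is a well-defined vector field on the corresponding part of $M$. Because $\exp\gamma$ is an isometry,
\begin{equation}\label{exact}
(\exp W_X)^*g=(\varphi_1^X)^*g .
\end{equation}
We have $W_0(p)\neq0$ and $|jW_0|\leq C\varepsilon$.

In coordinates on a lift, $\varphi^X_1(y)=y+\int_0^1X(\varphi^X_s(y))\,ds$, the map $\exp\gamma$ is $C\varepsilon$-close to the identity, and $\exp_y^{-1}z=z-y+O(|z-y|^2)$. Hence, with $C^2$ norms taken on $B(1)$,
\begin{equation}\label{lip}
|j(W_X-W_Y)-j(X-Y)|\leq C\big(\varepsilon+\|X\|_{C^2}+\|Y\|_{C^2}\big)\|X-Y\|_{C^2}.
\end{equation}

Fix a small $\varepsilon_1>0$, and call $X\in\mathcal X$ \emph{admissible} if $|jX|+\|X\|_\tau\leq\varepsilon_1$. For such $X$, the field $W_X$ is defined near $p$, by \eqref{korn}. Put
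\[
\mathcal D(X):=\|X\|_\tau+|jW_X|,\qquad\mathcal D:=\inf_{X\text{ admissible}}\mathcal D(X)\leq\mathcal D(0)\leq C\varepsilon .
\]
By \eqref{lip} with $Y=0$, every admissible $X$ satisfies
\begin{equation}\label{small}
|jX|\leq C(\mathcal D(X)+\varepsilon).
\end{equation}

\emph{Step 2: if $\mathcal D=0$, then (A) holds.} By \eqref{korn} and \eqref{small}, a minimizing sequence subconverges in $C^2_{\rm loc}(M)$ to a Killing field $K$ with $|jK|\leq C\varepsilon$ and $jW_K=0$. Since $W_0(p)\neq0$, we have $K\neq0$. The isometry $\varphi^K_1$ fixes $p$. Its differential there is $I+\nabla W_K$, which is symmetric, orthogonal and close to $I$. So $\varphi_1^K$ is the identity, and $W_K=0$ near $p$.

Let $K'$ be the image of $K$ under an isometry sufficiently close to the identity. Near $p$, the field $W_{K'}$ is shorter than the injectivity radius, and $\exp W_{K'}=\varphi_1^{K'}$ is the identity on $M$. So $W_{K'}=0$ there. Now \eqref{lip} and \eqref{korn} give $|j(K-K')|\leq C\varepsilon|j(K-K')|$. Hence $K'=K$, and $K$ is central.

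\emph{Step 3: if $\mathcal D>0$, then (B) holds.} Choose an admissible $X$ with $\mathcal D(X)\leq2\mathcal D$, and put
\[
v=\Phi^{-1}jX,\qquad\mu=N_{\Lambda\tau}(v),\qquad m=\mu+\mathcal D .
\]
By \eqref{small}, $m\leq C\varepsilon$. Since $m>\mu$, there is a $Y_0\in\mathcal X$ with $\|Y_0\|_{\Lambda\tau}+|jY_0-v|\leq m$. Let $Y$ be given by Lemma \ref{evolve}, and put $h=\Lie_Yg$ and $W=W_Y$. Then
\[
|\nabla^kh|\leq C_kme^{d/3},\qquad|jY-jX|\leq Cm .
\]
By \eqref{korn}, $\|X-Y\|_{C^2(B(1))}\leq Cm$, and then \eqref{lip} gives $|jW|\leq Cm$. Also $\|Y\|_{C^5(B(a+3))}\leq C(a)\varepsilon$. So $W$ is defined on $B(a+2)$, and $\|W\|_{C^3}\leq C(a)\varepsilon$ there.

We expand both sides of \eqref{exact}. The right side is $g+\int_0^1(\varphi^Y_s)^*h\,ds$. The left side is $g+\Lie_Wg$ plus a smooth function of $(W,\nabla W)$ which vanishes to second order. Hence, on $B(a+2)$,
\[
\|\Lie_Wg-h\|_{C^2}\leq C(a)\varepsilon\big(m+\|W\|_{C^3}\big).
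\]
By \eqref{korn}, $\|W\|_{C^3}\leq C(a)(m+\|\Lie_Wg\|_{C^2})$ on the same ball. For small $\varepsilon$ we conclude that
\begin{equation}\label{gauge}
\|\Lie_Wg-h\|_{C^2(B(a+2))}\leq C(a)\varepsilon m\leq m .
\end{equation}
Now \eqref{poly} gives $\|W\|_{C^3(B(a+1))}\leq Ca^Ce^{a/3}m$.

Let $\eta$ be a cutoff function which equals $1$ on $B(a)$, is supported in $B(a+1)$, and has $C^3$ norm at most $Ca^C$. Put $Y'=Y-\eta W\in\mathcal X$. Then
\[
\Lie_{Y'}g=(1-\eta)h+\eta(h-\Lie_Wg)-d\eta\otimes W^\flat-W^\flat\otimes d\eta .
\]
The second term is estimated by \eqref{gauge}. The others are supported where $d\geq a$, and the weight $e^{-d}$ makes them small. Moreover, $Y-Y'=W_Y$ on $B(1)$, so \eqref{lip} gives $|jW_{Y'}|\leq C\varepsilon m$. Altogether,
\[
\mathcal D(Y')\leq\big(Ca^Ce^{-a/2}+C(a)\varepsilon\big)m\leq\tfrac\delta4\,m,
\]
if $a$ is large and $\varepsilon$ is small. Since $|jY'|\leq C\varepsilon$, the field $Y'$ is admissible. Thus $\mathcal D\leq\frac\delta4(\mu+\mathcal D)$. It follows that $\mu>0$ and
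\[
N_\tau(\Phi v)\leq\|X\|_\tau\leq2\mathcal D\leq\delta\mu .
\]
So $v/\mu$ satisfies (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Assume (a), and let $\tau_k=\Lambda^k$. By Lemma \ref{evolve}, $\Phi$ maps the null space of $N_{\tau_{k+1}}$ injectively into that of $N_{\tau_k}$. So for large $k$ these null spaces have the same dimension, and $\Phi$ induces isomorphisms between the quotient spaces. With respect to the quotient Euclidean norms, these isomorphisms and their inverses are uniformly bounded.

Let $\mathcal B_k$ be the unit ball of $N_{\tau_k}$ in the quotient. It is a compact symmetric convex body. It contains the Euclidean unit ball, so $\Vol\mathcal B_k\geq c>0$.

Suppose that (B) holds at scale $\tau_k$. Then $\mathcal B_k$ contains $C^{-1}\Phi\mathcal B_{k+1}$, and also $\delta^{-1}\Phi v$ for some $v\in\partial\mathcal B_{k+1}$. Taking the convex hull, and comparing $\mathcal B_{k+1}$ with its John ellipsoid, we obtain
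\[
\Vol\mathcal B_k\geq c\,\delta^{-1}\Vol\mathcal B_{k+1}\geq2\Vol\mathcal B_{k+1},
\]
provided that $\delta$ is small. This cannot hold for all large $k$, since the volumes are finite and bounded below. So, for every small $\delta$, alternative (A) holds at infinitely many scales.

Letting $\delta\to0$, we obtain a sequence of nonzero central Killing fields with period one. They are Killing at all times, by forward and backward uniqueness \cite{CZ,K1}. The estimates in (b) follow from \eqref{centers} and \eqref{korn}.

Conversely, assume (b). At a zero of a nonzero Killing field with period one we have $|\nabla K_k|\geq2\pi$. So $K_k(p_k)\neq0$ for large $k$. The orbit of $p_k$ is then a closed curve of length $o(\sqrt{|t_k|})$ and total geodesic curvature $o(1)$. If the solution were noncollapsed, the injectivity radius at $p_k$ would be at least $c\sqrt{|t_k|}$. In normal coordinates, such a curve would contradict Fenchel's theorem.
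\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{three}]
Suppose that the fundamental group is finite and that there is no cigar limit. The universal cover has no cigar limit either, since Definition \ref{cigar} involves only pulled-back metrics. It is collapsed, since a finite quotient of a noncollapsed solution is noncollapsed. Theorem \ref{Main} applies to it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{center}]
If the solution were collapsed, Theorem \ref{Main} would give a nonzero central Killing field.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
We rule out a cigar limit along $(x_i,t_i)$. Case (i) is clear, because $2\lambda=R$ on $\Sigma\times\RR^{n-2}$. For the other cases, note that a cigar limit implies
\begin{equation}\label{const}
R(x_i,t_i-s/R_i)/R_i\longrightarrow1\qquad\text{for every }s>0 .
\end{equation}
In case (iii) the left side is at most $C/s$, a contradiction.

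In case (ii), write $Ric=\nabla^2F$ and identify each time slice with the soliton. Since $Ric>0$, the maximum point of $R$ is a critical point of $F$. We normalize $F$ to vanish there. Then $F$ grows linearly, $R\leq C/F$, and $|\nabla F|^2=\max R-R$. If the $x_i$ have a bounded subsequence, the limit has $Ric>0$, which is impossible for $n\geq3$. Otherwise, the points move along $\nabla F$ backward in time, and $F$ increases at a rate bounded below. The left side of \eqref{const} is then again at most $C/s$.
\end{proof}

\end{document}
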